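\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Av}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Def}{\medskip\noindent\textbf{Def:} }
\newcommand{\Pf}{\noindent\textbf{Proof:} }
\newcommand{\Step}[1]{\smallskip\noindent\textbf{#1}}
\newcommand{\fin}{\hfill$\square$\medskip}

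\title{Finite orbits of monodromies of Fuchsian systems\\ of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study tuples of $r\times r$ monodromy matrices whose conjugacy class has a
finite orbit under the braid group. For $r=2$, Tykhyy conjectured and Bronstein
and Maret proved that a Zariski dense tuple of this kind has at most six
non-scalar entries. We prove a bound in every rank. If the tuple generates a
completely reducible group with Zariski closure $G$, then all but at most
$Cr^4(\log r)^2$ of its entries commute with the identity component of $G$.
The constant $C$ is absolute, and nothing is assumed about the local
monodromies. An example shows that the best bound is at least $2r+2$. We
conjecture, but do not prove, that this is the exact value for simple groups.
\end{abstract}

\section{Introduction}

Consider a Fuchsian system of rank $r\geq2$,
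\[
\frac{dY}{dz}=\Big(\sum_{i=1}^n\frac{A_i}{z-a_i}\Big)Y,\qquad Y(z)\in GL(r,\C),
\]
with distinct points $a_i\in\C$. Continuation of $Y$ along the standard loops
$\gamma_1,\dots,\gamma_n$ gives a tuple $M=(M_1,\dots,M_n)$ of monodromy
matrices, defined up to a common conjugation. If $\sum A_i=0$, their product is
the identity. We do not need this relation, and we allow arbitrary tuples in
$GL(r,\C)^n$.

When the points $a_i$ move isomonodromically and change places, the tuple is
transformed by the braid group. Its generators act by
\[
b_i:\quad(\dots,M_i,M_{i+1},\dots)\longmapsto(\dots,M_iM_{i+1}M_i^{-1},M_i,\dots).
\]

\Def Two tuples related by a braid are {\it equivalent}. A tuple has a
{\it finite orbit} if the tuples equivalent to it fall into finitely many classes
under common conjugation. \fin

Finite orbits are the monodromy data of algebraic isomonodromic deformations; see
\cite{Co} for the precise relation.

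\Def We write $\Gamma$ for the group generated by the $M_i$, $G$ for its Zariski
closure, and $G^0$ for the identity component of $G$. The tuple is
{\it semisimple} if $\Gamma$ is completely reducible. \fin

Semisimple tuples represent the points of the character variety. For $r=2$ and
product one, the finite orbits were classified for $n=4$ in \cite{LT} and for
$n=5$ in \cite{Ty}. The classification for all $n$ conjectured in
\cite[\S11]{Ty} is now a theorem \cite{LLL,BM}. It implies that at most six
entries of a semisimple tuple with a finite orbit fail to commute with $G^0$.
Our goal is a statement of this kind in all ranks.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If a semisimple
tuple in $GL(r,\C)^n$, $r\ge2$, has a finite orbit, then all but at most
$Cr^4(\log r)^2$ of the matrices $M_i$ commute with $G^0$.
\end{theorem}

Schur's lemma gives the following case, which covers Zariski dense tuples in
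$SL_r$, $Sp_r$ and $SO_r$ ($r\ge3$ for the last).

\begin{corollary}\label{cor}
If the tuple has a finite orbit, $G^0$ acts irreducibly and no $M_i$ is scalar,
then $n\le Cr^4(\log r)^2$.
\end{corollary}

To our knowledge no bound on $n$, polynomial or otherwise, was known for general
$r$. In Section~\ref{example} we show that $n=2r+2$ occurs in
Corollary~\ref{cor}. So the best bound is at least linear, and we have not
determined its order of growth. For $r=2$ our theorem is weaker than \cite{BM}.

The proof has three parts. First, if the eigenvalues of the $M_i$ are
sufficiently spread out, a finite orbit forces the tuple to be unitary and
integral (Sections~\ref{formalism} and~\ref{large}). Second, a long tuple can be
braided into many non-commuting pairs, and this shows that some Galois conjugate
has such eigenvalues (Section~\ref{pairs}). Third, the product formula shows that
all Galois conjugates are then unitary (Section~\ref{galois}). Earlier work and
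the sources of the ideas are discussed in Section~\ref{discussion}. All constants
in $O(\cdot)$ are absolute.

\section{Admissible tuples}\label{admissible}

Let $R$ be a string of consecutive entries with product $u$, and let $c$ be the
preceding entry. The moves
\begin{equation}\label{moves}
(c,R)\mapsto(cRc^{-1},c),\qquad (c,R)\mapsto(R,u^{-1}cu)
\end{equation}
and their inverses are braids. In particular, any chosen entries can be brought
to the front unchanged, and commuting neighbours can be interchanged.

\begin{lemma}[cf.\ \cite{Ty}]\label{reduce}
The property of having a finite orbit is kept when entries are deleted, and when
two neighbouring entries are replaced by their product.
\end{lemma}

\Pf In the first case, bring the retained entries to the front and use the braids
on their strands. In the second case, lift a pure braid of the shorter tuple by
doubling one strand. \fin

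Let $V=V_1\oplus\dots\oplus V_m$, where each {\it block} $V_j$ is $\C^d$ with
$d\ge2$, and put $r=md$. Let $\cG=SL(d,\C)\wr S_m\subset GL(V)$. Let
$\cD=\bigoplus\End V_j$, and let $\cZ$ be its centre, the algebra of block
scalars.

\Def A subgroup $\Gamma\subset\cG$ is {\it admissible} if it is irreducible and
every unital subalgebra of $\End V$ stable under conjugation by $\Gamma$ is
contained in $\cZ$ or contains $\cD$. A tuple in $\cG^n$ is admissible if it
generates an admissible group. \fin

The main case is $m=1$. Several blocks are needed only when $G$ is disconnected.
Theorem~\ref{main} will be deduced in Section~\ref{proofmain} from the following
statement.

\begin{theorem}\label{core}
There is an absolute constant $C_1$ with the following property. Let $M\in\cG^n$
be admissible, with a finite orbit and with no entry in $\cZ$. If
$n\ge C_1r^4(\log r)^2$, then $\Gamma$ is finite.
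\end{theorem}

\Def For $A\in\cG$, a {\it cycle} of $A$ is the sum of the blocks in one orbit of
$\langle A\rangle$. For each cycle take the shortest arc in $\mathbb R/\Z$
containing $\arg\lambda/2\pi$ for all eigenvalues $\lambda$ of $A$ on that cycle.
The {\it spread} $s(A)$ is the largest length of these arcs. A {\it torsion
ratio} of $A$ is a root of unity $\zeta\ne1$ which is the ratio of two
eigenvalues on one cycle. \fin

If a cycle has $\ell\ge2$ blocks, the spectrum on it is invariant under
multiplication by $e^{2\pi i/\ell}$. Hence an element which moves a block has
spread at least $1/2$ and has a torsion ratio. Every element of finite order
outside $\cZ$ also has a torsion ratio.

Write $\|\zeta\|$ for the distance from $\arg\zeta/2\pi$ to $\Z$. An automorphism
$\sigma$ of $\C$, applied to the matrix entries, preserves admissibility and
finiteness of the orbit. If $\zeta$ is a torsion ratio of $A$, then
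$s(\sigma A)\ge\|\sigma\zeta\|$. We write $\Av$ for the average over the Galois
group of a Galois number field containing the numbers involved. For a root of
unity $\zeta\neq1$ the norm of $1-\zeta$ is a non-zero integer, so
$\Av|1-\sigma\zeta|\ge1$. Therefore
\begin{equation}\label{mean}
\Av\,\|\sigma\zeta\|\ge\frac1{2\pi}.
\end{equation}

\begin{lemma}\label{gens}
An admissible tuple contains a set $J$ of at most $r^4$ entries such that every
subgroup of $\Gamma$ containing $J$ is admissible.
\end{lemma}

\Pf Conjugation by the $M_i$ generates an algebra of operators on $\End V$, of
dimension at most $r^4$. Choose at most $r^4$ entries which generate it. A
subgroup containing them has the same stable subspaces in $\End V$ as $\Gamma$.
It is irreducible, because $U\subset V$ is invariant exactly when $\Hom(V,U)$ is
stable. \fin

\section{Parabolic formalism}\label{formalism}

Let $\Lambda$ be a subgroup of finite index in the pure braid group, and let $S$
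be the corresponding finite cover of the space of configurations
$(a_1,\dots,a_n)$. Put
\[
X=\{(x,z)\in S\times\C:\ z\ne a_i(x)\text{ for all }i\}.
\]
This is a smooth quasi-projective variety, and $\pi_1(X)=F_n\rtimes\Lambda$ with
$F_n=\langle\gamma_1,\dots,\gamma_n\rangle$.

\begin{lemma}\label{extend}
Let $M$ be admissible with a finite orbit. For a suitable $\Lambda$, the map
$\gamma_i\mapsto M_i$ extends to a homomorphism $\pi_1(X)\to\cG$.
\end{lemma}

\Pf Let $\Lambda$ fix the conjugacy class of $M$. Each $\beta\in\Lambda$ acts on
$M$ as conjugation by a matrix $g$, unique up to a scalar. This matrix normalizes
$\Gamma$. Hence it normalizes $\cZ$, the largest commutative $\Gamma$-stable
subalgebra, and so it permutes the blocks. Since $g\Gamma g^{-1}\subset\cG$ and
$\Gamma$ is transitive on the blocks, the determinants of $g$ on all blocks are
equal. So we may take $g\in\cG$, unique up to the group $\mu_d$ of $d$-th roots of
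unity. These matrices form a finitely generated linear group, which is residually
finite. It therefore has a subgroup of finite index meeting $\mu_d$ trivially.
Shrinking $\Lambda$, we can choose $\beta\mapsto g$ to be a homomorphism. \fin

Let $k$ be an algebraic closure of $\C(S)$ and let $K=k(z)$. The points
$a_1,\dots,a_n,\infty$ of $\mathbb P^1(k)$ are the {\it punctures}.

\Def A {\it parabolic bundle} is the space $H$ of rational sections of a vector
bundle on $\mathbb P^1_k$, with a valuation $\nu_p$ at every point $p$. Away from
the punctures $\nu_p$ is the order of vanishing. At a puncture it is any real
valuation with $\nu_p(fs)=\operatorname{ord}_pf+\nu_p(s)$ for $f\in K$.
Subspaces, quotients, duals and tensor products carry the induced valuations. For
a basis $e_1,\dots,e_h$ we put $\deg H=\sum_p\nu_p(e_1\wedge\dots\wedge e_h)$.
The slope is $\deg H/h$, and $\mu_{\min}(H)$ is the least slope of a non-zero
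quotient. \fin

We use the usual properties of slopes. The degree is additive in exact sequences.
If $H$ is spanned by the images of linear maps $H_j\to H$ which decrease no
valuation, then $\mu_{\min}(H)\ge\min_j\mu_{\min}(H_j)$. Finally,
\begin{equation}\label{tensor}
\mu_{\min}(H\otimes H')\ge\mu_{\min}(H)+\mu_{\min}(H').
\end{equation}
This follows from the Mehta--Seshadri theorem \cite{MS}, since $k$ is isomorphic
to $\C$ as an abstract field.

A local system on $X$ defines an algebraic flat bundle with regular singularities
\cite{De}, and hence a $K$-vector space $H$ with a connection $\nabla$. At a
puncture $p$ with local parameter $t$, let $\nu_p(s)$ be the supremum of the
$\alpha$ for which $s=O(|t|^\alpha)$ in a flat frame on a sector. This is
Deligne's parabolic structure. There is an orthogonal decomposition
\[
H\otimes_K k((t))=\bigoplus_{\alpha\in\mathbb R/\Z}H_\alpha,\qquad
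\nu_p(H_\alpha\setminus0)\subset\alpha+\Z,
\]
whose projectors are horizontal. The $\alpha$ which occur are the {\it weights}.
They are the numbers $-\arg\lambda/2\pi$, where $\lambda$ runs over the
eigenvalues of the local monodromy. A subspace preserved by $\nabla$ is called
{\it flat}. It has degree zero by the residue theorem, and restriction to a
general fibre of $X\to S$ turns it into an $F_n$-stable subspace of the monodromy
representation.

For $y\in\C$ consider the Schiffer-type vector field
\[
v_y=\frac1{z-y}\,\frac{\partial}{\partial z}
+\sum_{i=1}^n\frac1{a_i-y}\,\frac{\partial}{\partial a_i},
\]
and write $\nabla_y=\nabla_{v_y}$. By Cauchy's determinant, the $v_y$ span all
derivations of $K$ over $\C$. We have
\[
v_y(z-a_i)=-\frac{z-a_i}{(z-y)(a_i-y)},\qquad v_y(1/z)=-\frac1{z^2(z-y)}.
\]
So $v_y$ is logarithmic at every puncture, and $\nabla_y$ does not decrease the
valuations there. On $\mathbb P^1_k$ the field has a single simple pole, at
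$z=y$. This is why the next estimate does not depend on $n$.

For a subspace $N\subset H$ put $N_0=N$ and $N_{j+1}=N_j+\sum_y\nabla_yN_j$.

\begin{lemma}\label{degree}
Let $H$ be a flat space as above. Replace its valuations at the punctures by any
valuations which the operators $\nabla_y$ do not decrease. If, for the new
valuations, $\mu_{\min}(N)\ge-1$ and $N_\ell=H$, then
$\deg H\ge-(\ell+1)\dim H$.
\end{lemma}

\Pf Put $Q_0=N$ and $Q_j=N_j/N_{j-1}$. The operators $\nabla_y$ induce $K$-linear
maps $Q_j\to Q_{j+1}$ whose images span $Q_{j+1}$. Such a map decreases $\nu_y$ by
at most $1$ and decreases no other valuation. At the punctures this is the
hypothesis. At the other points it holds because $(z-y)\nabla_y$ preserves
regular sections. Hence $\mu_{\min}(Q_j)\ge-1-j$, and we add up the degrees. \fin

From now on $E$ denotes the space attached to the local system $V$ of
Lemma~\ref{extend}. It has no proper non-zero flat subspace. The flat subalgebras
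of $\End E$ defined by $\cZ$ and $\cD$ are denoted by the same letters.
Orthogonal complements refer to the form $\tr(ab)$.

\begin{lemma}\label{chain}
Let $N\subset\End E$ be a subspace such that $N^\perp$ is a unital subalgebra.
Then $N_{3r-3}$ is flat, and $N_{3r-3}^\perp$ is a subalgebra.
\end{lemma}

\Pf Put $\cK_j=N_j^\perp$. Then
$\cK_{j+1}=\{a\in\cK_j:\nabla_ya\in\cK_j\text{ for all }y\}$. By the Leibniz rule
all $\cK_j$ are subalgebras. To a unital subalgebra $\cA$ attach three integers
between $1$ and $r$, computed over $\overline K$:
\begin{itemize}
\item the length of the $\cA$-module $E$;
\item the length of $E/(\rad\cA)E$, its largest semisimple quotient;
\item the sum of the dimensions of the simple $\cA$-modules, which is the largest
number of non-zero orthogonal idempotents in $\cA$.
\end{itemize}
When $\cA$ shrinks, the first two cannot decrease and the third cannot increase.
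For the second, note that each simple quotient over the larger algebra has a
simple quotient over the smaller one. So for some $j\le3r-3$ all three integers
agree for $\cA=\cK_{j+1}$ and $\cB=\cK_j$. It suffices to prove that $\cA=\cB$.

By the first and third equalities, the simple $\cB$-modules remain simple and
pairwise non-isomorphic over $\cA$. Thus $\cB=\cA+\rad\cB$ and
$\rad\cA=\cA\cap\rad\cB$. The second equality now gives
$(\rad\cA)E=(\rad\cB)E$.

Let $x\in\rad\cA$. For $a\in\cA$ we have
$\tr(a\nabla_yx)=-\tr(x\nabla_ya)=0$, because $\nabla_ya\in\cB$. Also
$\nabla_yx$ lies in $\cB$, so it is orthogonal to $\rad\cB$. It is therefore
orthogonal to all of $\cB$, which means that $\nabla_yx\in\rad\cB$. It follows
that $(\rad\cA)E=(\rad\cB)E$ is a flat proper subspace of $E$. It must be zero.
Hence $\rad\cB=0$ and $\cA=\cB$. \fin

\section{Tuples with large total spread}\label{large}

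In this section $M$ is admissible, has a finite orbit, and satisfies
\begin{equation}\label{big}
\sum_{i=1}^ns(M_i)>3r^3 .
\end{equation}

\begin{lemma}\label{stable}
{\rm(a)} $E$ is stable: every proper non-zero subspace has negative degree.

{\rm(b)} Let $y\in\C$ and $\xi\in\End E$. If $\nu_y(\xi)\ge-1$ and
$\nu_p(\xi)\ge0$ for all $p\ne y$, then $\xi\in\cZ$.
\end{lemma}

\Pf Suppose that (a) fails. Choose a proper non-zero subspace $F$ of maximal
degree. Then $\mu_{\min}(F)\ge0$ and $\mu_{\min}((E/F)^\vee)\ge0$. Put
$N=\Hom(E/F,F)\subset\End E$. By (\ref{tensor}), $\mu_{\min}(N)\geq0$. The space
$N^\perp$ is the algebra of endomorphisms preserving $F$. We call this Case (a).

Suppose instead that (a) holds and that (b) fails for $\xi$. Put
$N=[\End E,\xi]$. Then $N^\perp$ is the commutant of $\xi$. We call this
Case (b).

In both cases, by Lemma~\ref{chain}, $H=N_{3r-3}$ is flat and $\cY=H^\perp$ is a
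flat subalgebra. We claim that $\cY$ does not contain $\cD$. In Case (b) this
would give $\xi\in\cZ$. In Case (a), $F$ would be the image of an idempotent of
$\cZ$. Idempotents of a flat commutative algebra are horizontal, so $F$ would be
flat, which is impossible. By admissibility, $\cY\subset\cZ$. Thus $\cY$ is the
algebra of scalars on certain sums of blocks. We call these sums $\cY$-blocks;
they are permuted by $\Gamma$.

\Step{Step 1. New valuations.} Fix $i$, and write $t=z-a_i$, $\nu=\nu_{a_i}$ and
$\widehat H=H\otimes k((t))$. Take an $\langle M_i\rangle$-orbit of $\cY$-blocks
whose sum contains a cycle on which $s(M_i)$ is attained. The projector on this
sum commutes with $M_i$. It defines a horizontal idempotent
$e\in\cY\otimes k((t))$ of valuation zero, commuting with the weight projectors.

Let $\alpha_1<\dots<\alpha_q$ be real representatives of the weights on the image
of $e$, chosen so that $\alpha_q-\alpha_1$ is minimal. Then
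$\alpha_q-\alpha_1\ge s(M_i)$. For $1\le j<q$ put $g_j=\alpha_{j+1}-\alpha_j$, and
let $P_j$ project onto the part of the image of $e$ with weights
$\alpha_1,\dots,\alpha_j$. Minimality gives $1-(\alpha_q-\alpha_1)\ge g_j$.
Hence, for any endomorphism $x$,
\begin{equation}\label{gap}
\text{the valuations of }P_jx(e-P_j)\text{ and }(e-P_j)xP_j
\text{ do not lie in }(-g_j,g_j).
\end{equation}
Define a valuation on $\widehat H$ by
\[
\nu'(x)=\min\Big(\nu(x),\ \min_{j}\big(\nu(\tr P_jx)-g_j\big)\Big).
\]
The $P_j$ are horizontal and $v_y$ is logarithmic, so $\nabla_y$ does not
decrease $\nu'$.

Consider the traceless linear combinations of $P_1,\dots,P_{q-1},e$ with constant
coefficients. They commute with $M_i$, so they have the same trace on all
$\cY$-blocks of the orbit. This trace is zero, so they lie in $\widehat H$.
Choose $c_1,\dots,c_{q-1}$ among them with $\tr(P_jc_l)=\delta_{jl}$. Then
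$\widehat H$ is the orthogonal sum of the lines spanned by the $c_j$ and of the
common kernel of the forms $\tr(P_j\,\cdot\,)$. Passing from $\nu$ to $\nu'$
lowers the valuation of $c_j$ by $g_j$ and does not change it on the kernel. So
the degree drops by $\sum g_j\ge s(M_i)$.

We make this change at every $a_i$. For the new valuations,
\begin{equation}\label{drop}
\deg H\le-\sum_is(M_i).
\end{equation}

\Step{Step 2. For the new valuations, $\mu_{\min}(N)\ge-1$.} Write $P=P_j$ and
$g=g_j$.

In Case (a) we show that $\nu'=\nu$ on $N$. Let $0\neq x\in N$, scaled by a power
of $t$ so that $-1<\nu(x)\le0$. We need $\nu(\tr Px)\ge\nu(x)+g$. The left side
is an integer or $+\infty$, and it is at least $\nu(x)$, so it is non-negative.
This suffices if $\nu(x)\le-g$. Suppose that $\nu(x)>-g$. By (\ref{gap}), both
$Px(e-P)$ and $(e-P)xP$ have valuation at least $g$. Since $e$ preserves $F$, we
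have $(exe)^2=0$. Therefore
\[
(PxP)^2=-Px(e-P)xP
\]
has positive valuation, and so do all eigenvalues of $PxP$. Thus
$\nu(\tr Px)\ge1\ge\nu(x)+g$.

In Case (b), $\xi$ commutes with $e$, so $[\xi,P]=(e-P)\xi P-P\xi(e-P)$. By
(\ref{gap}) this has valuation at least $g$. Since
$\tr(P[x,\xi])=\tr(x[\xi,P])$, we get $\nu'([x,\xi])\ge\nu(x)$. So the surjection
$\End E\to N$, $x\mapsto[x,\xi]$, decreases $\nu_y$ by at most $1$ and decreases
no other valuation. As $E$ is stable, $\mu_{\min}(\End E)\ge0$ by (\ref{tensor}).
Hence $\mu_{\min}(N)\ge-1$.

\Step{Step 3.} Lemma~\ref{degree} gives $\deg H\ge-(3r-2)r^2$. This contradicts
(\ref{drop}) and (\ref{big}). \fin

We now use the following known results. In them $X$ is any smooth connected
quasi-projective variety, $\overline X$ is a smooth projective compactification
with simple normal crossing boundary, and $L$ is an ample class on $\overline X$.

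\begin{itemize}
\item[(T1)] The parabolic Deligne extension of a local system has vanishing
characteristic numbers $\operatorname{par-deg}_L$ and
$\int\operatorname{par-ch}_{2,L}$ \cite[\S6]{Mo2}. A $\mu_L$-stable parabolic
bundle for which these numbers vanish carries a flat Hermitian metric adapted to
its parabolic structure \cite[Theorem 1.4, with zero Higgs field]{Mo1}.

\item[(T2)] Let $U$ be a unitary local system with $H^1(X,U)\ne0$. Then there is
a non-zero logarithmic $1$-form on $\overline X$ with values in the canonical
extension (residues in $[0,1)$) of $U$ or of $U^\vee$. This follows from the
mixed Hodge structure of \cite{Ti} on $H^1(X,U\oplus U^\vee)$, which equals
$F^1+\overline{F^1}$.

\item[(T3)] Let $U$ be an irreducible local system with trivial determinant and
$H^1(X,\End^0U)=0$. Then $U$ has quasi-unipotent monodromy at infinity, is
defined over the algebraic integers, and underlies a polarized complex variation
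of Hodge structure.
\end{itemize}
The statement (T3) combines three theorems. The conjugacy class of $U$ is open
among representations in $SL$, and quasi-unipotent representations are Zariski
dense \cite[Theorem 1.3]{EK}. Irreducible, cohomologically rigid, quasi-unipotent
local systems with finite determinant are integral \cite[Theorem 1.1]{EG}. Every
local system deforms to a polarized variation of Hodge structure
\cite[Theorem 10.5]{Mo1}. Here the only deformations of $U$ are its twists by
characters, and the twisting character is unitary by the determinant condition.

\begin{proposition}\label{unitary}
Let $M$ be admissible, with a finite orbit, and satisfying (\ref{big}). Then:
\begin{itemize}
\item[\rm(i)] $\Gamma$ is unitary, that is, it preserves a positive definite
Hermitian form;
\item[\rm(ii)] every $M_i$ has finite order, $\Gamma$ is conjugate to a group of
matrices with algebraic integer entries, and for every automorphism $\sigma$ of
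$\C$ the local system $\sigma V$ on $X$ underlies a polarized complex variation
of Hodge structure.
\end{itemize}
\end{proposition}

\Pf Choose $\overline X$ with a morphism $f:\overline X\to\overline S$ to a
projective compactification of $S$, equal to $S\times\mathbb P^1\to S$ over $S$.
Take ample classes $L$ on $\overline X$ and $L'$ on $\overline S$. Consider a
proper non-zero saturated subsheaf of the parabolic Deligne extension of $V$. Its
parabolic degree with respect to $L+qf^*L'$ is a polynomial in $q$.

The coefficient of $q^n$ is a fixed positive multiple of the degree on the
generic fibre. These degrees lie in finitely many cosets of $\Z$ and are negative
by Lemma~\ref{stable}(a), so they are bounded away from zero. The other
coefficients are degrees with respect to products of nef classes, so they are
bounded above independently of the subsheaf. Hence the Deligne extension is
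stable for large $q$.

By (T1) the bundle has a flat unitary connection $\nabla^0$ with the same
parabolic extension. Then $\omega=\nabla-\nabla^0$ is a logarithmic $1$-form on
$\overline X$ with values in the endomorphisms preserving the parabolic
filtration. Each $\xi=\omega(v_y)$ satisfies the hypothesis of
Lemma~\ref{stable}(b). The $v_y$ span the tangent space, so $\omega$ takes values
in $\cZ$. Pass to a finite cover of $X$ on which the monodromy preserves every
block. There each $V_j$ is a unitary local system twisted by a character. The
character is unitary because $\det V_j$ is trivial. So the monodromy group of $V$
is bounded, which proves (i).

The local system $\cD_0=\bigoplus\End^0V_j$ is unitary and self-dual. A
logarithmic form with values in its canonical extension also takes values in
$\cZ$, again by Lemma~\ref{stable}(b), and so it vanishes. By (T2),
$H^1(X,\cD_0)=0$.

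Let $X_1\to X$ be the cover corresponding to the stabilizer of $V_1$. Then $V$ is
the direct image of the irreducible local system $V_1$ on $X_1$, and
$H^1(X_1,\End^0V_1)=H^1(X,\cD_0)=0$. The same holds for every $\sigma V_1$. We
apply (T3) on $X_1$ and take direct images. The eigenvalues of $M_i$ are roots of
unity, so $M_i$ has finite order by (i). This proves (ii). \fin

\section{Construction of non-commuting pairs}\label{pairs}

By a {\it pair} we mean two neighbouring entries which do not commute. The next
lemma does not use finiteness of the orbit.

\begin{lemma}\label{mix}
An admissible tuple with no entry in $\cZ$ is equivalent to a tuple which begins
with at least $(n-7r^4)/2$ disjoint pairs.
\end{lemma}

\Pf By (\ref{moves}), a pair can be moved to the left at the cost of a common
conjugation of its two members. Choose an equivalent tuple with the largest
number of disjoint pairs, and put them in front. The remaining entries
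$h_1,h_2,\dots$ commute with one another. Put $q=(2r+1)^2$. Since $qr^2\le7r^4$,
it suffices to derive a contradiction when there are more than $qr^2$ remaining
entries.

\Step{Step 1. Many bases of one subspace.} Among the subspaces $U\subset\End V$
spanned by some of the $h_i$, choose one maximizing $\#\{i:h_i\in U\}-q\dim U$.
The maximum is positive, so $U\ne0$. For every subspace $U'\subset U$ spanned by
some of the $h_i$, at least $q(\dim U-\dim U')$ of the $h_i$ lie in
$U\setminus U'$. By Edmonds' base packing theorem \cite{Ed}, this condition means
that the $h_i$ include $q$ disjoint bases of $U$.

Group these bases into {\it packets} numbered $0,\dots,2r$, each consisting of
$2r+1$ bases. Call all other entries $c_1,\dots,c_l$. We arrange the tuple as
\[
(c_1,\dots,c_l,\ \text{packet }2r,\dots,\text{packet }1,\ \text{packet }0).
\]

\Step{Step 2. A short word.} We claim that there is a word $w$ of length at most
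$2r$ in the $c_j^{\pm1}$ such that $wUw^{-1}$ does not commute with $U$.
Otherwise all conjugates of $U$ by words of length at most $r$ commute with one
another. The commutative algebra generated by $U$ is not contained in $\cZ$. So
it contains an element $x\notin\cZ$ which is idempotent or nilpotent.

If $x$ is idempotent, consider the unital algebra generated by its conjugates by
words of length at most $j\le r$. These algebras are commutative and semisimple,
so they have dimension at most $r$, and two consecutive ones coincide. That
algebra is stable under all $c_j$ and commutes with $U$, so it is
$\Gamma$-stable. This contradicts admissibility.

If $x$ is nilpotent, consider instead the sum of the images of these conjugates.
Again two consecutive sums coincide, and they give a non-zero $\Gamma$-invariant
subspace. It is proper, because commuting nilpotent matrices are simultaneously
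strictly triangular. This contradicts irreducibility and proves the claim.

\Step{Step 3. Carrying the packets along the word.} Let $R$ be a string of
commuting entries which follows $c_l$, with product $u$. Using (\ref{moves}),
move $R$ unchanged to the left until it follows $c_j$. Perform a positive or
negative full twist of $R$ with $c_j$. Then move the new string, whose product we
call $u'$, unchanged back to its place. The effect is as follows.
\begin{itemize}
\item $R$ is conjugated by $c_j$ or by $u^{-1}c_j^{-1}$, according to the sign.
\item Every $c_i$ is conjugated by an element of $\langle u,u'\rangle$.
\item The $c_i$ with $i<j$ are unchanged, and those with $i>j$ are conjugated by
one common element. So at most one pair is destroyed.
\end{itemize}

Let $U_p$ be the conjugate of $U$ by the product of the last $p$ letters of $w$,
formed with the original $c_j$. At the $p$-th step we apply the move above to the
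string of packets $2r,\dots,p$, using the $p$-th letter of $w$ from the right.

Suppose that before this step $U_0,\dots,U_{p-1}$ generate a commutative algebra
$\cA$, that packet $j$ spans $U_j$ for $j<p$, and that the moving packets span
$U_{p-1}$. Suppose also that each $c_j$ differs from its original value by
conjugation with a unit of $\cA$. After the step, the moving packets span
$aU_pa^{-1}$ for a unit $a$ of $\cA$. If $U_p$ commutes with $\cA$, this space is
$U_p$, and the suppositions hold with $p+1$ in place of $p$. If not, then
$aU_pa^{-1}$ does not commute with some $U_j$, $j<p$, and we stop. By Step 2 we
stop after at most $2r$ steps.

At that moment at most $2r$ pairs have been destroyed, and packets $p$ and $j$
span subspaces which do not commute. Match the $2r+1$ bases of one packet with
those of the other, and choose two non-commuting entries from each matched
couple. The packets $0,\dots,p-1$ commute with one another, so we can place
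packet $j$ next to packet $p$. Within each packet the entries can be reordered
freely. We bring the chosen couples to the junction one after another and move
each of them away to the left. This creates $2r+1$ new pairs, contradicting
maximality. \fin

\begin{lemma}\label{torsion}
Let $M$ be admissible, with a finite orbit and with no entry in $\cZ$. If
$n\ge40r^4$, then conclusion {\rm(ii)} of Proposition~\ref{unitary} holds for
$M$, and some Galois conjugate of $M$ is unitary.
\end{lemma}

\Pf We first show that every entry has finite order. Braids permute the conjugacy
classes of the entries, so we may assume that $M$ is as in Lemma~\ref{mix}. Fix
an entry $M_i$ and a set $J$ as in Lemma~\ref{gens}. At least $15r^4$ of the
pairs $(A,B)$ avoid $J$ and $M_i$.

If $A$ or $B$ moves a block, it has a torsion ratio, and we leave this pair
alone. Otherwise we replace the pair by $AB$, and we claim that $AB$ has a
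torsion ratio. Some power of the full twist on this pair fixes the conjugacy
class of $M$. This power conjugates $A$ and $B$ by $(AB)^e$ for some $e\geq1$,
and it fixes the other entries. As $J$ generates an irreducible group, $(AB)^e$
commutes with $A$ and $B$. If $AB$ had no torsion ratio, then on each block it
would be a polynomial in $(AB)^e$. Then $A$ would commute with $AB$, and hence
with $B$. This proves the claim.

The new tuple is admissible, has a finite orbit by Lemma~\ref{reduce}, and
contains $M_i$. At least $15r^4$ of its entries have a torsion ratio. Since
$15r^4/2\pi>3r^3$, the inequality (\ref{mean}) shows that some Galois conjugate
of it satisfies (\ref{big}). By Proposition~\ref{unitary}, $M_i$ has finite
order.

So every entry of $M$ has a torsion ratio. By (\ref{mean}) again, some conjugate
$\sigma M$ satisfies (\ref{big}). Proposition~\ref{unitary} applies to
$\sigma M$, and its conclusion (ii) is invariant under automorphisms of $\C$.
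\fin

\section{Galois conjugates of the tuple}\label{galois}

It remains to exclude the Galois conjugates with small total spread. We need two
estimates.

\begin{lemma}\label{roots}
Let $\zeta\ne1$ be a root of unity and let $0<u\le1/e$. The proportion of
$\sigma$ with $\|\sigma\zeta\|\le u$ is $O(u\log(1/u))$.
\end{lemma}

\Pf Let $q$ be the order of $\zeta$. The proportion is at most
\[
\frac{2}{\varphi(q)}\,\#\{1\le a\le uq:\ (a,q)=1\}.
\]
If $q\le u^{-2}$, this is at most $2uq/\varphi(q)=O(u\log q)$, as required. If
$q>u^{-2}$, inclusion--exclusion bounds it by $2u+2\cdot2^{\omega(q)}/\varphi(q)$,
where $\omega(q)$ is the number of prime divisors of $q$. Comparing the factors
prime by prime gives $2^{\omega(q)}/\varphi(q)\le6q^{-1/2}<6u$. \fin

\begin{lemma}\label{hodge}
Let $A,B$ be the monodromies, along fixed simple loops around $0$ and $1$, of a
polarized complex variation of Hodge structure of rank $r$ on
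$\Omega=\{|z|<3\}\setminus\{0,1\}$. In the Hodge norm at the base point, the
operator norms of $A^j$ and $B^j$ for $0\le j\le r$ are at most
$\exp(O(r\log r))$.
\end{lemma}

\Pf Pull back to the universal cover $\{|w|<1\}$. Write the Higgs field as
$\phi\,dw$, with components $\phi_p:E^p\to E^{p-1}$, and let $f_p$ be the square
of the operator norm of $\phi_p$. For $\rho<1$ put
$\lambda=\rho^2/(\rho^2-|w|^2)^2$, so that
$\partial\bar\partial\log\lambda=2\lambda$. Let $m_p$ be the maximum of
$f_p/\lambda$ on $|w|<\rho$.

Suppose that $m_p>0$. At a point where the maximum is attained, choose unit
vectors $v\in E^p$ and $v'\in E^{p-1}$ with $\phi v=\sqrt{f_p}\,v'$. Extend $v$
and $\ell=\langle\,\cdot\,,v'\rangle$ to local holomorphic sections whose
covariant derivatives vanish at this point. The function
$\psi=\log\big(|\ell(\phi v)|^2/(|v|^2|\ell|^2)\big)$ is at most $\log f_p$, with
equality at the point. The Hodge bundles have curvature $\phi^*\phi-\phi\phi^*$.
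So at this point
\[
2\lambda\ \ge\ \partial\bar\partial\psi
=|\phi v|^2-|\phi^*v|^2-|\phi v'|^2+|\phi^*v'|^2\ \ge\ 2f_p-f_{p+1}-f_{p-1}.
\]
Hence $2m_p-m_{p-1}-m_{p+1}\le2$. A string of consecutive non-zero $m_p$ has
length at most $r-1$, so $m_p\le r^2/4$. Letting $\rho\to1$, we find that the
operator norm of $\phi$ is at most $r/(2(1-|w|^2))$.

The flat connection differs from a metric connection by
$\phi\,dw+\phi^*d\bar w$. So parallel transport along a path of hyperbolic length
$\Delta$ has norm at most $e^{r\Delta/2}$. The points $0$ and $1$ are cusps of
$\Omega$. By going into the cusp before winding, we represent the $j$-th power of
either loop by a loop of length $O(\log(2+j))$. \fin

\noindent\textbf{Proof of Theorem~\ref{core}:} We take $C_1$ large, so that
$n\ge40r^4$. By Lemma~\ref{torsion}, all $M_i$ have finite order and $\Gamma$ is
conjugate into $GL(r,\mathcal O)$, where $\mathcal O$ is the ring of integers of
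a Galois number field. We enlarge this field whenever necessary. If all Galois
conjugates of $\Gamma$ are unitary, then the matrix entries are algebraic
integers with bounded conjugates, and $\Gamma$ is finite.

So suppose that the set $\mathcal N$ of $\sigma$ with $\sigma\Gamma$ non-unitary
is not empty. Let $\varepsilon$ be its proportion in the Galois group, and put
$\eta=12r^3/n$, which we may assume to be less than $e^{-2}$. By
Proposition~\ref{unitary},
\begin{equation}\label{small}
\sum_is(\sigma M_i)\le3r^3=\eta n/4\qquad(\sigma\in\mathcal N).
\end{equation}

\Step{Step 1. Few conjugates are non-unitary.} Choose a torsion ratio $\zeta_i$
of each $M_i$. For $\sigma\in\mathcal N$, at least $3n/4$ indices satisfy
$\|\sigma\zeta_i\|\le\eta$. Averaging over $\sigma$ and using Lemma~\ref{roots},
we get
\begin{equation}\label{eps}
\varepsilon=O(\eta\log(1/\eta)).
\end{equation}

\Step{Step 2. An algebraic integer.} Fix $\sigma_0\in\mathcal N$. By
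Lemma~\ref{mix} we may assume that $M$ has at least $n/4$ disjoint pairs. By
(\ref{small}), one of them, $(A,B)$, has $s(\sigma_0A)+s(\sigma_0B)\le\eta$.
After a braid we may assume that $(A,B)=(M_1,M_2)$. Since $\eta<1/2$, both
matrices preserve every block. Choose a block on which they do not commute. On
this block, every ratio of two distinct eigenvalues of $A$, or of $B$, is a root
of unity of order at least $1/\eta$.

On this block choose spectral projectors $P$ of $A$ and $Q$ of $B$ with
$[P,Q]\ne0$. Let $\lambda$ be the eigenvalue belonging to $P$, and put
$f_A(x)=\prod(x-\mu)$, the product over the other distinct eigenvalues of $A$ on
the block. Then $f_A(A)=aP$ on the block, where $a=f_A(\lambda)$. Define $f_B$
and $b$ in the same way.

For $\sigma\notin\mathcal N$, the matrices $\sigma P$ and $\sigma Q$ are
orthogonal projectors. So $[\sigma P,\sigma Q]=\frac14[2\sigma P-1,2\sigma Q-1]$
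is skew-Hermitian and has norm at most $1/2$. Such a $\sigma$ exists by
Lemma~\ref{torsion}, so $[P,Q]$ has an eigenvalue $x\ne0$. The number $\tau=abx$
is an eigenvalue of $[f_A(A),f_B(B)]$. It is therefore a non-zero algebraic
integer, and
\[
|\sigma\tau|\le\tfrac12|\sigma(ab)|\qquad(\sigma\notin\mathcal N).
\]

For $\sigma\in\mathcal N$ we use the variation of Hodge structure on $\sigma V$.
Take the base configuration to be $a_1=0$, $a_2=1$ and $a_i=i+1$ for $i\ge3$, and
restrict to the subset $\Omega$ of its fibre. The polynomials $\sigma f_A$ and
$\sigma f_B$ have degree less than $r$, and the absolute values of the
coefficients of each add up to at most $2^r$. By Lemma~\ref{hodge},
\[
\log|\sigma\tau|\le O(r\log r)\qquad(\sigma\in\mathcal N).
\]

\Step{Step 3. The product formula.} Since $\Av\log|\sigma\tau|\ge0$, the two
bounds give
\begin{equation}\label{product}
(1-\varepsilon)\log2\le\Av\log|\sigma(ab)|
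+\Av\Big[1_{\mathcal N}\log\frac1{|\sigma(ab)|}\Big]+O(\varepsilon r\log r).
\end{equation}
Up to a root of unity, $ab$ is a product of fewer than $2r$ factors $1-\zeta$,
where $\zeta$ has order $q\ge1/\eta$. The norm of $1-\zeta$ from $\Q(\zeta)$ is
$p$ if $q$ is a power of a prime $p$, and it is $1$ otherwise. Hence
\[
\Av\log|1-\sigma\zeta|\le\frac{2\log q}q\le2\eta\log(1/\eta).
\]
Also $|1-\sigma\zeta|\ge\|\sigma\zeta\|$. By Lemma~\ref{roots} and (\ref{eps}),
\begin{align*}
\Av\Big[1_{\mathcal N}\log\frac1{|1-\sigma\zeta|}\Big]
&\le\varepsilon\log(1/\eta)+\Av\log^+\frac{\eta}{\|\sigma\zeta\|}\\
&\le\varepsilon\log(1/\eta)+\int_0^\eta O(u\log(1/u))\,\frac{du}u
=O(\eta\log^2(1/\eta)).
\end{align*}
Thus (\ref{product}) becomes
\[
\log2\le O\big(r\eta\log(1/\eta)\,(\log(1/\eta)+\log r)\big).
\]
The expression on the right increases with $\eta$ for $\eta<e^{-2}$. Since
$\eta\le12/(C_1r\log^2r)$, it is $O(\log^2C_1/C_1)$, uniformly in $r\geq 2$. For
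large $C_1$ this is a contradiction. \fin

\section{Proof of the main theorem}\label{proofmain}

Let $M$ be semisimple with a finite orbit. Then $G$ is reductive, and its Lie
algebra is $\fs\oplus\fz$, with $\fs$ semisimple and $\fz$ the centre. A matrix
$M_i$ commutes with $G^0$ exactly when it acts trivially on $\fs$ and on $\fz$.
A subgroup of finite index in the pure braid group acts on $M$ through
conjugation by elements of the normalizer $G^+$ of $G$ in $GL(r,\C)$.

\Step{Part 1. The action on $\fs$.} Each irreducible $\fs$-constituent of $\C^r$
is a tensor product of irreducible modules over the simple ideals of $\fs$. Let
$I$ be the set of isomorphism classes of the non-trivial factors that occur.
Their dimensions add up to at most $r$, every simple ideal is represented, and
$G^+$ permutes $I$.

Take one $G$-orbit $\{V_1,\dots,V_m\}$ in $I$, put $V=\bigoplus V_j$, and form
the group $\cG$. An element $g\in G^+$ preserving this orbit induces isomorphisms
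between the blocks which intertwine $x\in\fs$ with $gxg^{-1}$. They are unique up
to scalars. Normalizing their determinants, we get a homomorphism from this
subgroup of finite index in $G^+$ to $\cG/(\cG\cap\cZ)$.

Lift the images of the $M_i$ to $\cG$. As $\cG\cap\cZ$ is finite, there are
finitely many lifts, so the lifted tuple has a finite orbit. Delete its entries
lying in $\cZ$; the corresponding $M_i$ act trivially on the ideals belonging to
our orbit. The remaining entries generate a group $\Gamma'$ whose Zariski closure
has as its Lie algebra the image of $\fs$. So $\Gamma'$ is infinite. It is
irreducible, since it is transitive on the pairwise non-isomorphic $\fs$-modules
$V_j$.

We check that $\Gamma'$ is admissible. Let $\cK$ be a $\Gamma'$-stable unital
subalgebra. The subspace $(\rad\cK)V$ is invariant and proper, so $\cK$ is
semisimple. Write $V=\bigoplus_aU_a\otimes U'_a$ with $\cK=\bigoplus_a\End U_a$.
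The group $\Gamma'$ is transitive on the indices $a$. The Lie algebra $\fs$
normalizes $\cK$, so it acts on each summand through actions on $U_a$ and $U_a'$.

If $\fs$ acts trivially on the $U_a$, then $\cK$ commutes with $\fs$, and
$\cK\subset\cZ$. Otherwise each $U_a$ has a non-trivial irreducible constituent.
Suppose that $U'_a$ has one too. Their tensor product is a sum of blocks, so both
are modules over one and the same simple ideal. Their product is then reducible,
and its Cartan component has a larger Casimir eigenvalue than its other
components. But all blocks have the same Casimir eigenvalue, because they are
conjugate under automorphisms of $\fs$. Hence $\fs$ acts trivially on $U_a'$. The
blocks are pairwise non-isomorphic, so $\dim U'_a=1$ and $\cK\supset\cD$.

By Theorem~\ref{core}, fewer than $C_1(\dim V)^4(\log\dim V)^2$ entries remain
after the deletion. Summing over the $G$-orbits in $I$, we see that at most
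$C_1r^4(\log r)^2$ of the $M_i$ act non-trivially on $\fs$.

\Step{Part 2. The action on $\fz$.} Put $\Phi=G/G^0$ and $T=G^0/[G^0,G^0]$, and
identify $\fz$ with $X_*(T)\otimes\C$. The group $G^+$ acts on $\fz$ through a
finite group, since it permutes the weights of $\fz$ in $\C^r$. So we can choose
$\Lambda$ acting trivially on $\Phi$ and on $T$. Let $\Pi$ be the kernel of
$F_n\to\Phi$. The monodromy gives a homomorphism $\Pi\to T$ with Zariski dense
image. It is $F_n$-equivariant and $\Lambda$-invariant.

Compose it with the maps $T=X_*(T)\otimes\C^\times\to X_*(T)\otimes\Q$ given by
all group homomorphisms $\C^\times\to\Q$. The images of these composites span
$X_*(T)\otimes\Q$. Otherwise a non-trivial character of $T$ would map the
finitely generated group $\Pi$ to a torsion group, which would be finite,
contrary to density.

Let $W$ be a non-trivial irreducible $\Phi$-constituent of $\fz$, of dimension
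$h$. By the above there is a non-zero $\Lambda$-invariant class in
$\Hom(\Pi,W)^\Phi=H^1(F_n,W)$. Regard $W$ as a local system on $X$ on which
$\Lambda$ acts trivially. Since $W^{F_n}=0$, we have
$H^1(X,W)=H^1(F_n,W)^\Lambda\ne0$. The same holds for every conjugate
$\sigma W$.

By (T2), there is a non-zero logarithmic form $\omega$ with values in the
canonical extension of $\sigma W$ or of its dual. Let $H$ be the corresponding
flat space, and let $N$ be the line spanned by a non-zero vector $\omega(v_y)$.
Then $N_{h-1}=H$ by irreducibility. Replace the valuations at the $a_i$ by their
integer parts. We still have $\deg N\ge-1$, while $-\deg H$ becomes the sum of
the fractional parts of the weights at all $a_i$.

For each $M_i$ acting non-trivially on $W$, choose an eigenvalue $\zeta_i\ne1$ of
this action. Lemma~\ref{degree} gives $\sum_i\|\sigma\zeta_i\|\le h^2$ for every
$\sigma$. By (\ref{mean}), there are at most $2\pi h^2$ such indices $i$. Since
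$\dim\fz\le r$, at most $2\pi r^2$ of the $M_i$ act non-trivially on $\fz$.

Parts 1 and 2 together prove Theorem~\ref{main}. \fin

\section{Example and conjecture about the exact bound}\label{example}

\begin{proposition}
For every $r\ge2$ there is a tuple of $2r+2$ non-scalar matrices with product one
and with a finite orbit, for which $G^0$ acts irreducibly and $\fs$ is simple.
\end{proposition}

\Pf For $r=2$ see \cite[\S11]{Ty} and \cite{BM}. Let $r\ge3$ and $d=r+2$. A
general rational function $f$ of degree $d$ has $2d-2=2r+2$ simple branch points.
The fibres $f^{-1}(z)$ define a homomorphism from the fundamental group of the
complement of the branch points to the mapping class group of the sphere with $d$
marked points. It sends the standard loops to half twists. It is surjective by
Zariski's theorem, because the fibres form a general line in the space of binary
forms of degree $d$. Its conjugacy class is constant in families. Up to
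precomposition with M\"obius maps, only finitely many $f$ have a given branch
set. So this conjugacy class has a finite braid orbit.

Take the rank one local system on the $d$-punctured sphere with monodromy
$e^{4\pi i/d}$ at every puncture. The mapping class group acts projectively on
its first cohomology, which has dimension $r$. This action is irreducible and
preserves a Hermitian form of signature $(1,r-1)$ \cite{DM,McM}. Lift the images
of the $2r+2$ half twists to matrices of determinant one with product one. There
are finitely many such lifts, so the orbit is finite. The matrices are not
scalar, since they are projectively conjugate and generate an irreducible group.

The real Zariski closure of this group is reductive and non-compact, so it has
real rank one. It has no central split torus, because the two isotropic
eigenlines of such a torus would span an invariant plane. So it has a unique
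non-compact simple factor. Each non-trivial irreducible summand of $\C^r$ under
this factor is indefinite, so there is only one. This summand is
$\Gamma$-invariant and therefore equals $\C^r$. Hence this factor is irreducible,
and it is the only simple factor. Its complexification is simple because it has
real rank one and an irreducible Hermitian representation of signature $(1,r-1)$;
the one exception to be ruled out, $\mathfrak{so}(1,3)$ with $r=4$, cannot occur,
since a half twist acts as a complex reflection with eigenvalue
$-e^{\pm4\pi i/6}\ne\pm1$, which does not normalize it. \fin

\noindent\textbf{Conjecture.} {\it Suppose that $M_1\cdots M_n=1$, that the orbit
is finite, that no $M_i$ is scalar, that $G^0$ acts irreducibly, and that $\fs$
is simple. Then $n\le2r+2$.}

\medskip
For $r=2$ this is the theorem of \cite{BM}. We have not proved it for any
$r\ge3$. Simplicity cannot be dropped: tensoring two rank two examples with
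disjoint sets of six punctures gives $n=12$ in rank $4$.

\section{Discussion}\label{discussion}

The closest earlier results are in rank two. Tykhyy \cite{Ty} classified the
non-triangular finite orbits for five matrices, starting from \cite{LT}, and
formulated the general conjecture. Triangular tuples were treated by Cousin and
Moussard \cite{CM}. Lam, Landesman and Litt \cite{LLL} settled the Zariski dense
case when some local monodromy has infinite order. Bronstein and Maret \cite{BM}
completed the proof by an induction based on the list of \cite{LT}. They also
report that Deroin, Landesman, Litt and Tholozan independently proved the rank
two statement for large $n$. Our proof uses none of these classifications and no
computer calculation.

In higher rank and genus zero, Michel \cite{Mi} studied tuples of Euclidean
reflections. Bronstein, Le Fils and Maret \cite{BLM} recently classified the
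fixed points of the pure mapping class group for $PU(2,1)$.

The general plan comes from Landesman and Litt \cite{LL1}, who proved that a
representation of a genus $g$ surface group with a finite orbit has finite image
when $g\ge r^2$. They too extend the representation to a family of curves and
pass through unitarity, rigidity and integrality. Stability of general
isomonodromic deformations in higher genus is studied in \cite{BHH,LL2}. In genus
zero it can fail for every $n$, as the representations of Deroin and Tholozan
\cite{DT} show. Lemma~\ref{stable} says that it fails only when the total spread
is at most $3r^3$.

The non-unitary Galois conjugates of small spread therefore need a separate
argument. Our treatment of them is modelled on Blichfeldt's theorem \cite{Bl}
that a non-scalar element of a finite primitive group cannot have its eigenvalues
close together. Playing all places against one another is in the spirit of
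Breuillard's height gap theorem \cite{Br}, which we do not use.
Lemma~\ref{hodge} is a quantitative form of the Ahlfors--Schwarz lemma for period
maps \cite{GS}; for related maximum principles see \cite{DL}. The example of
Section~\ref{example} combines two classical constructions, Hurwitz spaces and
the Burau representation at a root of unity.

In our bound, a factor $r^2$ comes from working in $\End E$, a factor $r$ from
the number of derivatives in Lemma~\ref{chain}, and a factor $r(\log r)^2$ from
the product formula. A linear bound would require improvements at all three
places, and in Lemmas~\ref{gens} and~\ref{mix}.

\section*{Conclusions}

In a semisimple tuple of rank $r$ with a finite braid orbit, all but
$O(r^4\log^2r)$ matrices commute with the identity component of the algebraic
monodromy group. In particular, in each rank there are no Zariski dense finite
orbits with sufficiently many non-scalar matrices. The best bound is at least
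$2r+2$, and its exact value remains open for $r\ge3$.

\begin{thebibliography}{99}\small
\bibitem{BHH} I. Biswas, V. Heu, J. Hurtubise, Isomonodromic deformations of
logarithmic connections and stable parabolic vector bundles, arXiv:1807.11148.
\bibitem{Bl} H. F. Blichfeldt, {\it Finite collineation groups}, University of
Chicago Press, 1917.
\bibitem{Br} E. Breuillard, A height gap theorem for finite subsets of
$GL_d(\overline{\Q})$ and nonamenable subgroups, Ann. of Math. 174 (2011).
\bibitem{BLM} S. Bronstein, T. Le Fils, A. Maret, Pure mapping class group fixed
points in $PU(2,1)$, arXiv:2611.09874.
\bibitem{BM} S. Bronstein, A. Maret, Tykhyy's conjecture on finite mapping class
group orbits, arXiv:2409.04379.
\bibitem{Co} G. Cousin, Algebraic isomonodromic deformations of logarithmic
connections on the Riemann sphere and finite braid group orbits on character
varieties, Math. Ann. 367 (2017).
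\bibitem{CM} G. Cousin, D. Moussard, Finite braid group orbits in
$\mathrm{Aff}(\C)$-character varieties of the punctured sphere, Int. Math. Res.
Not. (2018).
\bibitem{DL} S. Dai, Q. Li, Domination results in $n$-Fuchsian fibers in the
moduli space of Higgs bundles, Proc. London Math. Soc. 124 (2022).
\bibitem{De} P. Deligne, {\it \'Equations diff\'erentielles \`a points singuliers
r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem{DM} P. Deligne, G. D. Mostow, Monodromy of hypergeometric functions and
non-lattice integral monodromy, Publ. Math. IH\'ES 63 (1986).
\bibitem{DT} B. Deroin, N. Tholozan, Supra-maximal representations from
fundamental groups of punctured spheres to $PSL(2,\mathbb R)$, Ann. Sci. \'Ec.
Norm. Sup\'er. 52 (2019).
\bibitem{Ed} J. Edmonds, Lehman's switching game and a theorem of Tutte and
Nash-Williams, J. Res. Nat. Bur. Standards 69B (1965).
\bibitem{EG} H. Esnault, M. Groechenig, Cohomologically rigid local systems and
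integrality, Selecta Math. 24 (2018).
\bibitem{EK} H. Esnault, M. Kerz, Local systems with quasi-unipotent monodromy at
infinity are dense, Israel J. Math. 257 (2023), arXiv:2101.00487.
\bibitem{GS} P. Griffiths, W. Schmid, Locally homogeneous complex manifolds, Acta
Math. 123 (1969).
\bibitem{LLL} Y. H. J. Lam, A. Landesman, D. Litt, Finite braid group orbits on
$SL_2$-character varieties, arXiv:2308.01376.
\bibitem{LL1} A. Landesman, D. Litt, Canonical representations of surface groups,
Ann. of Math. 199 (2024).
\bibitem{LL2} A. Landesman, D. Litt, Geometric local systems on very general
curves and isomonodromy, J. Amer. Math. Soc. 37 (2024).
\bibitem{LT} O. Lisovyy, Y. Tykhyy, Algebraic solutions of the sixth Painlev\'e
equation, J. Geom. Phys. 85 (2014).
\bibitem{McM} C. T. McMullen, Braid groups and Hodge theory, Math. Ann. 355
(2013).
\bibitem{MS} V. B. Mehta, C. S. Seshadri, Moduli of vector bundles on curves with
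parabolic structures, Math. Ann. 248 (1980).
\bibitem{Mi} J. Michel, Hurwitz action on tuples of Euclidean reflections,
J. Algebra 295 (2006).
\bibitem{Mo1} T. Mochizuki, Kobayashi--Hitchin correspondence for tame harmonic
bundles and an application, Ast\'erisque 309 (2006).
\bibitem{Mo2} T. Mochizuki, Kobayashi--Hitchin correspondence for tame harmonic
bundles II, Geom. Topol. 13 (2009).
\bibitem{Ti} K. Timmerscheidt, Mixed Hodge theory for unitary local systems,
J. Reine Angew. Math. 379 (1987).
\bibitem{Ty} Y. Tykhyy, Finite orbits of monodromies of rank two Fuchsian
systems, arXiv:2010.08477.
\end{thebibliography}

\end{document}
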